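\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cS}{\mathcal S}
\newcommand{\bY}{\mathbf Y}
\newcommand{\up}{^{\uparrow}}

\begin{document}

\title{The Realization Problem Beyond Separativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a realization theorem for exchange rings that does not assume separativity. If a countable refinement monoid satisfies two further interpolation axioms, then its quotient by its group of units, when it has an order-unit, is the monoid of finitely generated projective modules of an exchange algebra. The monoids so realized include all countable cancellative ones, all countable weakly divisible separative ones, and a unitary extension of every countable conical monoid with order-unit.
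\end{abstract}
\maketitle

Ara and O'Meara \cite{AO} used a universal construction to produce a nilpotent regular element that is not unit-regular. Their algebra is non-separative but is not an exchange ring, and they expressed the hope that such constructions would bear on the Separativity Problem of \cite{AGOP}. Behind that problem stands a larger one. For an exchange ring $R$, the monoid $V(R)$ of isomorphism classes of finitely generated projective modules is a conical refinement monoid with order-unit. The \emph{Realization Problem} asks whether every countable monoid of this kind occurs, for an exchange ring or even for a regular ring \cite{A,Lev}.

For general rings there is no obstruction: by Bergman \cite{B} and Bergman--Dicks \cite{BD}, every conical monoid with order-unit comes from a hereditary algebra. For regular rings, Ara, Bosa and Pardo \cite{ABP} realized the finitely generated refinement monoids in 2020, and this was extended in 2026 to the countable super adaptable monoids \cite{ABCPV}. Ara and Goodearl \cite{AG2} realized some particular wild monoids. They had earlier suggested that universal localization should lead to exchange algebras with much less tame monoids \cite{AG1}. All the monoids realized by exchange rings in these papers are separative.

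We realize, up to isomorphism, a class of monoids in which separativity can fail as badly as it can in any conical monoid. Say that a commutative monoid $L$ has \textbf{graded interpolation} if it has refinement and satisfies the following two conditions.
\begin{enumerate}
\item[(I)] If $x+c=y+c$ and $x+d=y+d$, then $x+w=y+w$ for some $w\le c,d$.
\item[(II)] Given finitely many equations $x_i+n_ic=y_i+n_ic$ with $n_i\ge1$, there is a decomposition $c=c_1+c_2$ such that they all remain true with $c_1$, and with $c_2$, in place of $c$.
\end{enumerate}
Theorem \ref{T:main} says that if $L$ is countable and has an order-unit, then $L$ modulo its units is $V(R)$ for an exchange algebra $R$. Section 3 shows how large this class is. In particular, it contains non-separative monoids.

The algebra $R$ is a limit of universal localizations of finite-dimensional hereditary algebras. Over a finite field, solving one instance of the exchange property generically creates only finitely many new projective modules, and graded interpolation assigns them classes. The main difficulty is that this step might force new isomorphisms between old projectives, just as the exchange property forces one in the example of \cite{AO}. We control these by keeping the classes constant along rational curves of submodules.

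The Realization Problem is not settled here in full. Our rings are not claimed to be regular, and we do not claim that every countable conical refinement monoid is covered by the theorem.

\section{Preliminaries}

Monoids are commutative, and $x\le y$ means that $y=x+z$ for some $z$. A monoid has \textbf{refinement} if, whenever $x_1+x_2=y_1+y_2$, there is a $2\times2$ matrix with row sums $x_i$ and column sums $y_j$. It is \textbf{conical} if $0$ is its only unit. We write $\bar L$ for the conical monoid obtained by factoring the group of units out of $L$. A monoid is \textbf{separative} if $2x=x+y=2y$ implies $x=y$. Equivalently, $c$ cancels from $x+c=y+c$ whenever $c\le nx,ny$ for some $n$ \cite[Lemma 2.1]{AGOP}. By the Goodearl--Nicholson criterion \cite{N}, $R$ is an \textbf{exchange ring} exactly when each $x\in R$ admits an idempotent $e\in xR$ with $1-e\in(1-x)R$.

Our first lemma explains the term ``graded interpolation''.

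\begin{lemma}\label{L:graded}
Let $L$ have graded interpolation. Let $T$ be a monoid with a homomorphism $\deg\colon T\to\mathbb Z$, generated by finitely many elements of degree $0$, elements $k_1,\dots,k_r$ of degree $1$, and elements $l_1,\dots,l_s$ of degree $-1$, where $r,s\ge1$. Then every homomorphism $\mu\colon\deg^{-1}(0)\to L$ extends to $T$.
\end{lemma}

\begin{proof}
We first strengthen (I).

\smallskip
$(*)$ \emph{If finitely many equations become true on adding any sum of $n$ terms from $c_1,\dots,c_m$, repetitions allowed, then they become true on adding $nw$, for some $w\le c_1,\dots,c_m$.}
\smallskip

For $n=1$ and one equation, iterate (I). If $w$ serves for some of the equations, write $c_j=w+c_j'$. Add $w$ to the next equation and find $w'\le c_1',\dots,c_m'$ for the result. Then $w+w'$ serves for all of them. For $n>1$, the case $n=1$ gives $c_j=w+c_j'$ such that the equations hold on adding $w$ and any $n-1$ of the $c_j$. That is, they hold on adding $nw$ and any $n-1$ of the $c'_j$. Induction gives $w'\le c'_1,\dots,c_m'$, and again $w+w'$ serves.

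Put $e_{ij}=\mu(k_i+l_j)$, so that $e_{ij}+e_{i'j'}=e_{ij'}+e_{i'j}$. We claim that every matrix satisfying these identities has the form $e_{ij}=\kappa_i+\lambda_j$. Use induction on $r+s$. A single row or column is trivial, and the $2\times2$ case is refinement. Otherwise we may assume $s\ge3$. Take a solution $\kappa_i,\lambda_j$ for the first $s-1$ columns. The equations
\[
e_{is}+\kappa_{i'}=e_{i's}+\kappa_i
\]
hold on adding any $\lambda_j$. By $(*)$ they become true once a suitable common summand of the $\lambda_j$ is transferred to all the $\kappa_i$. Induction applied to the $r\times2$ matrix $(\kappa_i,e_{is})$ now gives $\kappa_i=\kappa_i'+p$ and $e_{is}=\kappa_i'+q$. The elements $\kappa_i'$ and $\lambda_1+p,\dots,\lambda_{s-1}+p,q$ prove the claim.

By R\'edei's theorem, $T$ is finitely presented. In each defining relation, collect pairs $k_i+l_j$ into the degree zero part. It follows that a solution of $e_{ij}=\kappa_i+\lambda_j$ defines an extension of $\mu$ provided it satisfies finitely many further relations. Each of them either has $n\ge1$ of the $\kappa_i$ on both sides and no $\lambda_j$ (a \emph{positive} relation), or the other way around (a \emph{negative} relation).

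Fix one solution. A positive relation of degree $n$ holds on adding any $n$ of the $\lambda_j$, because it then has degree zero. Once true, it stays true when a common element is added to all the $\kappa_i$. So repeated use of $(*)$ gives $\lambda_j=\lambda_j^\circ+w$ such that the $\kappa_i+w$ satisfy all positive relations. Symmetrically, $\kappa_i=\kappa_i^\circ+w'$ where the $\lambda_j+w'$ satisfy all negative relations. With $c=w+w'$, the positive relations hold for the $\kappa_i^\circ+c$ and the negative ones for the $\lambda_j^\circ+c$. Split $c=c_1+c_2$ by (II). Then $k_i\mapsto\kappa_i^\circ+c_1$, $l_j\mapsto\lambda_j^\circ+c_2$ is the required extension.
\end{proof}

From now on $F$ is a finite field, $H$ is a finite-dimensional hereditary $F$-algebra, and $H$-modules are right modules, finite-dimensional unless the context says otherwise. For a class $\mathcal A$ of modules, $\cS(\mathcal A)$ consists of the modules having a filtration whose factors embed in members of $\mathcal A$. It is closed under submodules and extensions. A monoid-valued function on it is \textbf{additive} if it vanishes on $0$ and is additive on short exact sequences.

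\begin{lemma}\label{L:schanuel}
A function $\nu$ on the submodules of members of $\mathcal A$, with $\nu(0)=0$, extends to an additive function on $\cS(\mathcal A)$ if and only if
\begin{equation}\label{E:S}
\nu(Y_1)+\nu(Y_2')=\nu(Y_2)+\nu(Y_1')\quad\text{whenever}\quad Y_1/Y_1'\cong Y_2/Y_2'.
\end{equation}
An additive function satisfies \eqref{E:S} throughout $\cS(\mathcal A)$.
\end{lemma}

\begin{proof}
For an additive function, both sides of \eqref{E:S} equal its value on the pullback of $Y_1$ and $Y_2$ over their common quotient, as in Schanuel's lemma.

Conversely, \eqref{E:S} makes $\nu$ an isomorphism invariant. We must show that two admissible filtrations $(A_i)$ and $(B_j)$ of a module give the same sum. Each monotone path through the grid $A_i\cap B_j$ is an admissible filtration, and the two extreme paths are the given ones. Consider one square, with corners
\[
D=A_i\cap B_j,\quad D_1=A_{i-1}\cap B_j,\quad D_2=A_i\cap B_{j-1},\quad D_0=D_1\cap D_2.
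\]
The embeddings $D_2/D_0\to D/D_1$ and $D_1/D_0\to D/D_2$ have the same cokernel. By \eqref{E:S}, moving the path across this square does not change the sum.
\end{proof}

Fix a module $E$ with projective resolution $0\to P_1\to P_0\to E\to0$, and write $\cS=\cS(\{H,E\})$. Let $\Lambda=H_E$ be the universal localization of $H$ at $P_1\to P_0$. The map $H\to\Lambda$ is a ring epimorphism, and the $\Lambda$-modules are the $H$-modules on which $\Hom(E,-)$ and $\Ext^1(E,-)$ vanish. The next result is essentially Schofield's description of $V(\Lambda)$ \cite{S}. We include a proof of the form we need.

\begin{proposition}\label{P:schofield}
Let $\mu\colon\cS\to L$ be additive, with $\mu(E)$ a unit.
\begin{enumerate}
\item The functor $-\otimes_H\Lambda$ is exact on $\cS$, and its values are, up to isomorphism, exactly the finitely generated projective $\Lambda$-modules.
\item The rule $[N\otimes\Lambda]\mapsto\mu(N)$ defines a homomorphism $V(\Lambda)\to\bar L$.
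\item If $Q$ is projective and $x\in\End_\Lambda(Q\otimes\Lambda)$, there are $N\supseteq Q$ with $N/Q$ an iterated extension of copies of $E$, and $\xi\colon Q\to N$, such that $\xi\otimes\Lambda=x$ under the identification $Q\otimes\Lambda=N\otimes\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
A submodule $Y$ of $E$ is $P/P_1$ with $P\subseteq P_0$ projective, and $P_1\otimes\Lambda\to P\otimes\Lambda$ is split injective. So $\Tor_1(Y,\Lambda)=0$ and $Y\otimes\Lambda$ is projective. The same follows for every $Y\in\cS$.

Write $\bar\mu$ for $\mu$ modulo units. Let $\cS_0$ consist of the $K\in\cS$ with $K\otimes\Lambda=0$ and $\bar\mu(K)=0$. It contains $E$, is closed under extensions, and contains the kernel and image of every map from one of its members to a member of $\cS$. Call a module \emph{null} if it has the form $A/A'$ with $A,A'\in\cS_0$. We need three facts about null modules.
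\begin{itemize}
\item $\Tor_1(-,\Lambda)$ vanishes on them, and so on their submodules.
\item If $Y\in\cS$ and $Y/Y'$ is null, then $\bar\mu(Y)=\bar\mu(Y')$, by \eqref{E:S}.
\item The kernel of a map $f\colon A/A'\to B/B'$ of null modules is null. Indeed, the pullback $C$ of $A\to B/B'\leftarrow B$ lies in $\cS_0$, and $\ker(C\to B)$ is the preimage of $\ker f$ in $A$.
\end{itemize}

Given $N\in\cS$, construct $N=N_0\subseteq N_1\subseteq\cdots$ and $0=K_0\subseteq K_1\subseteq\cdots$, with $K_i\subseteq N_i$ and $K_i\in\cS_0$, as follows. Let $K_{i+1}/K_i$ be the trace of $E$ in $N_i/K_i$. Then $K_{i+1}$ is an image of an extension of some $E^m$ by $K_i$, so it lies in $\cS_0$. Let $N_{i+1}$ be the universal extension of a power of $E$ by $N_i$. Since $\Ext^1(E,N_i)\to\Ext^1(E,N_i/K_i)$ is onto, $\varinjlim N_i/K_i$ is a $\Lambda$-module. All the connecting maps become isomorphisms over $\Lambda$, so this limit is $N\otimes\Lambda$.

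Let $\bar N_i$ be the image of $N_i$ in $N\otimes\Lambda$. The kernel of $N_i\to\bar N_i$ is $\ker(K_j\to N_j/N_i)$ for large $j$, and so lies in $\cS_0$. Consequently every $\bar N_j/\bar N_i$ is null. Taking $N=Q$ and using projectivity gives (3).

Take $N$ free, let $P$ be a $\Lambda$-summand of $N\otimes\Lambda$, and put $Y_i=P\cap\bar N_i$. The maps $Y_i\otimes\Lambda\to Y_{i+1}\otimes\Lambda$ are injective, because $Y_{i+1}/Y_i$ embeds in a null module. Their limit $P$ is finitely generated, so $P=Y_i\otimes\Lambda$ for some $i$. Replacing $Y_i$ by its preimage in $N_i$ completes (1).

Finally, suppose $N\otimes\Lambda=N'\otimes\Lambda$ with $N,N'\in\cS$. Choose indices with $\bar N'_0\subseteq\bar N_i\subseteq\bar N'_j\subseteq\bar N_k$. Then $\bar N_i/\bar N_0'$ is the kernel of $\bar N'_j/\bar N'_0\to\bar N_k/\bar N_i$, so it is null. If $Y$ is the preimage of $\bar N_0'$ in $N_i$, then \eqref{E:S} gives $\bar\mu(N')=\bar\mu(Y)=\bar\mu(N_i)=\bar\mu(N)$. This proves (2).
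\end{proof}

A \textbf{pencil} in a module $N$ is an $H\otimes F(t)$-submodule $\mathcal Y$ of $N\otimes F(t)$. For $a\in\{0,1\}$, let $\mathcal O$ be the local ring of $F[t]$ at $t-a$. The \textbf{fibre} $\mathcal Y_a\subseteq N$ is the reduction of $\mathcal Y\cap(N\otimes\mathcal O)$ modulo $t-a$. It has the same dimension as $\mathcal Y$. An additive function $\mu$ on $\cS$ is \textbf{rigid} if $\mu(\mathcal Y_0)=\mu(\mathcal Y_1)$ for every pencil in every member of $\cS$.

\begin{lemma}\label{L:pencil}
Let $\mu$ be additive on $\cS$.
\begin{enumerate}
\item Let $N,N'\in\cS$, let $\mathcal Y$ be a pencil in $N$, and let $g\in\Hom(N,N')[t]$, with value $g_a$ at $a$. Put $\mathcal K=\mathcal Y\cap\ker g$ and $\mathcal I=g\mathcal Y$. If $D\subseteq g_a\mathcal Y_a$ and $N'/D\in\cS$, then
\[
\mu(\mathcal Y_a\cap\ker g_a)+\mu(g_a\mathcal Y_a/D)=\mu(\mathcal K_a)+\mu(\mathcal I_a/D).
\]
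\item If $\mu(\mathcal Y_0)=\mu(\mathcal Y_1)$ for all pencils in $E$, then $\mu$ is rigid. When $E$ is a direct sum, it suffices to check each summand.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\pi=t-a$. For $j\ge0$, consider the $y\in\mathcal Y\cap(N\otimes\mathcal O)$ with $gy\in\pi^j(N'\otimes\mathcal O)$. Let $C_j$ consist of their reductions, and $B_{j+1}$ of the reductions of the elements $\pi^{-j}gy$. Then $C_1=\mathcal Y_a\cap\ker g_a$ and $B_1=g_a\mathcal Y_a$, and $y\mapsto\pi^{-j}gy$ induces isomorphisms
\[
C_j/C_{j+1}\cong B_{j+1}/B_j\qquad(j\ge1).
\]
The $B_j$ increase to $\mathcal I_a$. The $C_j$ contain $\mathcal K_a$, and so decrease to it by a count of dimensions. By \eqref{E:S}, $\mu(C_j)+\mu(B_j/D)$ does not depend on $j$.

(2) Apply (1) with $g$ a quotient map and $D=0$. It shows that the members of $\cS$ whose pencils satisfy the condition are closed under extensions. They are clearly closed under submodules. They include the projectives, since the two fibres are then projective with the same composition factors, hence isomorphic.
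\end{proof}

\section{Main result}

\begin{theorem}\label{T:main}
Let $L$ be a countable monoid with graded interpolation, let $u$ be an order-unit of $\bar L$, and let $F$ be a finite field. Then there is a countable exchange $F$-algebra $R$ with an isomorphism $V(R)\cong\bar L$ taking $[R]$ to $u$.
\end{theorem}

Fix $L$. A \textbf{stage} is a triple $(H,E,\mu)$ in which $\mu\colon\cS\to L$ is additive and rigid and $\mu(E)$ is a unit.

We enlarge stages as follows. Given a nonzero projective $H$-module $Q$ and $r\in\{1,2\}$, put
\[
H'=\begin{bmatrix}H&\Hom(Q,H)^r\\0&F^r\end{bmatrix}.
\]
This algebra is hereditary. An $H'$-module $\bY$ consists of an \emph{underlying} $H$-module $Y$ and linear \emph{structure maps} $\varphi_i\colon\Hom(Q,Y)\to V_i$ for $1\le i\le r$. The functions
\[
\chi_i(\bY)=\dim\operatorname{coker}\varphi_i-\dim\ker\varphi_i
\]
are additive. Induction $Y\mapsto Y\up$ is exact, and the structure maps of $Y\up$ are identities. The new indecomposable projectives $Q_i$ are one-dimensional, and $\Hom(Q_i,Y\up)=\Hom(Q,Y)$. In particular, the identity of $Q$ gives an embedding $h_i\colon Q_i\to Q\up$.

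A stage $(H',E\up\oplus S,\mu')$ \textbf{extends} $(H,E,\mu)$ if $\mu'(Y\up)=\mu(Y)$ for $Y\in\cS$. Writing $\Lambda'$ for its localization, we then have an induction functor from projective $\Lambda$-modules to projective $\Lambda'$-modules, compatible with the maps to $\bar L$.

\subsection*{Solving an exchange problem}

Fix a stage, a projective $Q$, and $x\in\End(Q\otimes\Lambda)$ with $x\ne0,1$. Take $N$ and $\xi_1=\xi$ from Proposition \ref{P:schofield}(3), and define $\xi_2$ so that $\xi_1+\xi_2$ is the inclusion $Q\to N$. Thus $\xi_2$ represents $1-x$, and both $\xi_i$ are nonzero. The element $\epsilon=\mu(N/Q)$ is a unit.

A \emph{row} is a submodule of $N$ containing $\xi_1Q$, and a \emph{column} is one containing $\xi_2Q$. There are finitely many of each. For a row $Y$ and a column $Z$, embed $Q$ in $Y\oplus Z$ by $(\xi_1,\xi_2)$. Then $(Y\oplus Z)/Q$ is an extension of $(Y+Z)/Q$ by $Y\cap Z$, so it lies in $\cS$. Put
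\[
e(Y,Z)=\mu\big((Y\oplus Z)/Q\big)=\mu(Y\cap Z)+\mu\big((Y+Z)/Q\big).
\]

The following lemma is where rigidity is needed. Consider a direct sum $A=A_1\oplus\dots\oplus A_s$ of members of $\cS$, in which $m$ designated summands are copies of $N$. Identify their sum with $N\otimes F^m$. Let $Y\subseteq A$ be a submodule, and let $W_1,W_2\subseteq F^m$ be subspaces with $\xi_iQ\otimes W_i\subseteq Y$.

Let $Y_j\subseteq A_j$ consist of the $j$th coordinates of those elements of $Y$ whose earlier coordinates vanish. Let $J_i$ be the set of positions of first nonzero coordinates of vectors of $W_i$. Then $|J_i|=\dim W_i$, and $\xi_iQ\subseteq Y_j$ for $j\in J_i$.

\begin{lemma}\label{L:order}
Suppose $\dim W_1=\dim W_2$, and let $\sigma\colon J_1\setminus J_2\to J_2\setminus J_1$ be a bijection. Then
\begin{equation}\label{E:sum}
\sum_{j\notin J_1\cup J_2}\mu(Y_j)+\sum_{j\in J_1\cap J_2}\mu(Y_j/Q)+\sum_{j\in J_1\setminus J_2}e(Y_j,Y_{\sigma j})
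\end{equation}
depends neither on $\sigma$ nor on the order of the summands $A_j$.
\end{lemma}

\begin{proof}
Let $n=\dim W_i$. The $W_i$ have a common complement, so some linear map $g_1\colon F^m\to F^n$ is bijective on both. We regard any linear map $F^m\to F^n$ as a map $A\to N^n$ that vanishes on the undesignated summands. Since $\xi_1+\xi_2$ is the inclusion, $g_1Y\supseteq Q^n$. We show that \eqref{E:sum} equals
\begin{equation}\label{E:rho}
\mu(Y\cap\ker g_1)+\mu(g_1Y/Q^n),
\end{equation}
which involves neither $\sigma$ nor the order.

Let $\tau$ act on $A_j\otimes F(t)$ as $t^j$, and let $\mathcal Y=\tau(Y\otimes F(t))$. Then $\mathcal Y_1=Y$ and $\mathcal Y_0=\bigoplus Y_j$. Index a basis of $F^n$ by $J_1$. Let $g_0$ send the $j$th coordinate vector to the $j$th basis vector for $j\in J_1$, do the same to the $\sigma j$th coordinate vector for $j\in J_1\setminus J_2$, and kill the others. Then $g_0\mathcal Y_0\supseteq Q^n$, and \eqref{E:sum} is
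\[
\mu(\mathcal Y_0\cap\ker g_0)+\mu(g_0\mathcal Y_0/Q^n).
\]

Put $g=(1-t)g_0+tg_1$. The map $g\tau$ is bijective on each $W_i\otimes F(t)$, because it is so at $t=1$. Hence $\mathcal I=g\mathcal Y$ contains $Q^n\otimes F(t)$, and it defines a pencil in $(N/Q)^n\in\cS$. By Lemma \ref{L:pencil}(1), the elements \eqref{E:sum} and \eqref{E:rho} are the values of $\mu(\mathcal K_a)+\mu(\mathcal I_a/Q^n)$ at $a=0$ and $a=1$. These agree by rigidity.
\end{proof}

\begin{lemma}\label{L:exchange}
The stage has an extension, with $r=2$, over which
\[
\big(xh_1,\,(1-x)h_2\big)\colon(Q_1\oplus Q_2)\otimes\Lambda'\longrightarrow Q\up\otimes\Lambda'
\]
is an isomorphism.
\end{lemma}

\begin{proof}
Let $S$ be the cokernel of the embedding $(\xi_1h_1,\xi_2h_2)\colon Q_1\oplus Q_2\to N\up$. Its underlying module is $N$, and its structure maps are the projections $\Hom(Q,N)\to\Hom(Q,N)/F\xi_i$. Localizing at $E\up\oplus S$ makes the displayed map invertible, so only $\mu'$ has to be found. Its domain is $\cS'=\cS(\mathcal A)$, where $\mathcal A$ consists of $S$ and the $B\up$ with $B\in\cS$.

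\smallskip
\emph{Step 1: a graded monoid.} Let $T_0\subseteq L$ be the submonoid generated by $\mu(\cS)$ and $-\epsilon$. It is finitely generated, since $H$ and $E$ have finitely many submodules. A \emph{word} is a formal sum of an element of $T_0$, symbols $k(Y)$ of degree $1$ for rows $Y$, and symbols $l(Z)$ of degree $-1$ for columns $Z$.

A word of degree zero has a \emph{value} in $T_0$, found by pairing off its symbols and replacing $k(Y)+l(Z)$ by $e(Y,Z)$. By Lemma \ref{L:order}, applied to a direct sum of rows and columns, the pairing does not matter. Identify two words of equal degree if they have the same value after adding any word of the opposite degree. This is a congruence. The quotient is a graded monoid $T$ as in Lemma \ref{L:graded}, with degree zero part $T_0$. To compare two words of degree $n>0$ it is enough to add $n$ symbols $l(Z)$ in all possible ways, and similarly for $n<0$.

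By Lemma \ref{L:graded}, the inclusion of $T_0$ in $L$ extends to $T$. So it suffices to find a rigid additive $\nu\colon\cS'\to T$ with $\nu(B\up)=\mu(B)$ and $\nu(S)=\epsilon$.

\smallskip
\emph{Step 2: definition of $\nu$.} For $Y\subseteq N$ let $I(Y)=\{i:\xi_iQ\subseteq Y\}$. For $I\subseteq I(Y)$ define $[Y,I]\in T$ by
\[
[Y,\emptyset]=\mu(Y),\quad[Y,\{1\}]=k(Y),\quad[Y,\{2\}]=l(Y),\quad[Y,\{1,2\}]=\mu(Y/Q).
\]
Put $q_1=l(N)-\epsilon$ and $q_2=k(N)-\epsilon$. We claim that
\begin{equation}\label{E:unmark}
[Y,I]+q_i=[Y,I\setminus\{i\}]\qquad(i\in I).
\end{equation}
For $I=\{1\}$ this says $e(Y,N)=\mu(Y)+\epsilon$, which is clear. For $I=\{1,2\}$ and $i=2$, adding $l(Z)$ turns it into
\[
\mu(Y/Q)+\mu(Z)=\mu(Y\cap Z)+\mu\big((Y+Z)/Q\big).
\]
This is \eqref{E:S} for $Z/(Y\cap Z)\cong(Y+Z)/Y$. The other cases are symmetric.

Let $\bY$ be a submodule of a member of $\mathcal A$, with underlying module $Y$, and let $b_i=\dim\operatorname{coker}\varphi_i$. Set
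\[
\nu(\bY)=[Y,I(Y)]+b_1q_1+b_2q_2.
\]
Here, if the member is some $B\up$, we interpret $I(Y)$ as empty and $[Y,\emptyset]$ as $\mu(Y)$. In either case $\chi_i(\bY)$ is $b_i-1$ for $i\in I(Y)$, and is $b_i$ otherwise. The values on $B\up$ and $S$ are the required ones.

\smallskip
\emph{Step 3: additivity.} We verify \eqref{E:S}. Suppose $\bY_1/\bY_1'\cong\bY_2/\bY_2'$, and let $\bY\subseteq\bY_1\oplus\bY_2$ be the pullback. Its underlying module $Y$ lies in $A_1\oplus A_2$, where $A_j$ underlies the member of $\mathcal A$ containing $\bY_j$. Designate $A_j$ when that member is $S$. The kernel of the $i$th structure map of $\bY$ is $\xi_i\otimes W_i$ for a subspace $W_i\subseteq F^m$. Let $a_i=\chi_i(\bY)+\dim W_i$ be the dimension of its cokernel.

For the order $A_1,A_2$, the modules $Y_j$ defined before Lemma \ref{L:order} underlie $\bY_1$ and $\bY_2'$. Put
\[
w=\sum_j\big[Y_j,\{i:j\in J_i\}\big],\qquad m_i=|\{j:i\in I(Y_j)\}|.
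\]
Additivity of $\chi_i$, followed by $m_i-\dim W_i$ applications of \eqref{E:unmark} for each $i$, gives
\[
\nu(\bY_1)+\nu(\bY_2')=\sum_j[Y_j,I(Y_j)]+\sum_i(\chi_i(\bY)+m_i)q_i=w+a_1q_1+a_2q_2.
\]
In the same way $\nu(\bY_2)+\nu(\bY_1')=w'+a_1q_1+a_2q_2$, where $w'$ is formed using the order $A_2,A_1$.

It remains to see that $w=w'$ in $T$. Both have degree $n=\dim W_1-\dim W_2$, and by symmetry we may assume $n\ge0$. Given columns $Z_1,\dots,Z_n$, append $n$ designated copies of $N$ to $A_1\oplus A_2$. Replace $Y$ by $Y\oplus Z_1\oplus\dots\oplus Z_n$, and add the new coordinate vectors to $W_2$. The values of $w+\sum l(Z_p)$ and $w'+\sum l(Z_p)$ are now the sum \eqref{E:sum} for two different orders. They agree by Lemma \ref{L:order}. Thus $\nu$ extends to $\cS'$, by Lemma \ref{L:schanuel}.

\smallskip
\emph{Step 4: rigidity.} By Lemma \ref{L:pencil}(2), we need only consider a pencil in $S$ or in $E\up$. Let $\mathcal Y$ be its underlying pencil. In the first case let $I$ be the set of $i$ with $\xi_iQ\subseteq\mathcal Y$, and in the second let $I=\emptyset$. Let $b_i$ be the $F(t)$-dimension of the cokernel of its $i$th structure map. Passing to a fibre preserves $\chi_i$, so by \eqref{E:unmark} the value of $\nu$ on the fibre at $a$ is
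\[
[\mathcal Y_a,I]+b_1q_1+b_2q_2.
\]
If $I$ is $\emptyset$ or $\{1,2\}$, this is independent of $a$ by rigidity of $\mu$. If $I=\{1\}$, then for each column $Z$ the modules $(\mathcal Y_a\oplus Z)/Q$ are the fibres of a pencil in $(N\oplus Z)/Q\in\cS$. Hence $e(\mathcal Y_0,Z)=e(\mathcal Y_1,Z)$ for all $Z$, which says that $k(\mathcal Y_0)=k(\mathcal Y_1)$ in $T$. The case $I=\{2\}$ is symmetric.
\end{proof}

\subsection*{Adjoining an isomorphism}

The second step is Bergman's universal isomorphism \cite{B}, for which we must also keep track of units and rigidity.

\begin{lemma}\label{L:iso}
If $P$ and $P'$ are projective $H$-modules whose values agree in $\bar L$, then they become isomorphic over some extension of the stage.
\end{lemma}

\begin{proof}
If one of them is zero, keep $H$ and $\mu$ and add the other to $E$. Otherwise take $Q=P\oplus P'$ and $r=1$. The two projections of $Q$ embed $Q_1$ in $P\up$ and in $(P')\up$. Let $S$ and $S'$ be the cokernels. Localizing at $E\up\oplus S\oplus S'$ makes $P$ and $P'$ isomorphic.

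Put $q=\mu(P)$, $\nu(S)=0$, and let $\nu(S')$ be a unit with $\nu(S')+q=\mu(P')$. A proper submodule $\bY$ of $S$ or $S'$ has injective structure map, as does every submodule of $B\up$ for $B\in\cS$. For these modules put $\nu(\bY)=\mu(Y)+\chi_1(\bY)q$.

We check \eqref{E:S}, assuming as we may that the common quotient is nonzero. The number
\[
b=\chi_1(\bY_1)+\chi_1(\bY_2')=\chi_1(\bY_2)+\chi_1(\bY_1')
\]
is at least $-1$. If $b\ge0$, the required equation is \eqref{E:S} for the underlying modules, with $bq$ added. If $b=-1$, then both $\bY_j$ belong to $\{S,S'\}$, and both $\bY'_j$ have bijective structure map. The kernel of the structure map of $\bY_j/\bY_j'$ is then spanned by the surjection $Q\to Y_j/Y_j'$. These two surjections therefore have the same kernel in $P\oplus P'$. This forces $\bY_1=\bY_2$ and $\bY_1'=\bY_2'$, so there is nothing to prove.

Thus $\nu$ extends additively. The fibres of a proper pencil in $S$ or $S'$ are proper and have the same $\chi_1$. Rigidity therefore follows from that of $\mu$ and Lemma \ref{L:pencil}(2).
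\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Begin with $H=F$ and $E=0$, and give the projective $U=H$ a value lifting $u$. Besides the two steps above, we may pass from $H$ to $H\times F$ and give the new simple projective any value in $L$.

Each localization is countable. So, by the usual diagonal enumeration, there is a sequence of stages $(H_n,E_n,\mu_n)$, with localizations $\Lambda_n$, such that:
\begin{enumerate}
\item[(a)] each element of $L$ is the value of a projective $H_n$-module for some $n$;
\item[(b)] any two projective $H_n$-modules with the same value in $\bar L$ become isomorphic at a later stage;
\item[(c)] for each projective $H_n$-module $Q$ and each $x\in\End(Q\otimes\Lambda_n)$, either $x$ becomes $0$ or $1$, or Lemma \ref{L:exchange} is applied to its image at a later stage.
\end{enumerate}

Let $\mathcal P$ be the direct limit of the categories of finitely generated projective $\Lambda_n$-modules. Proposition \ref{P:schofield} gives a homomorphism from its monoid of isomorphism classes to $\bar L$, which is onto by (a). Every object of $\mathcal P$ is the image of an idempotent $x$ as in (c). If $x\ne0,1$, Lemma \ref{L:exchange} identifies this image with $Q_1$. So every object is isomorphic to one coming from a projective $H_n$-module, and the homomorphism is injective by (b).

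Let $R=\End_{\mathcal P}(U)$. Idempotents split in $\mathcal P$, and since $u$ is an order-unit, every object is a summand of some $U^m$. Hence $V(R)\cong\bar L$, with $[R]$ corresponding to $u$.

Finally, let $x\in R$ with $x\neq0,1$, and let $r_1,r_2$ be the components of the inverse of $(xh_1,(1-x)h_2)$. Then $e=xh_1r_1$ is an idempotent in $xR$, and $1-e=(1-x)h_2r_2$ lies in $(1-x)R$. So $R$ is an exchange ring.
\end{proof}

\section{The monoids realized}

Cancellative refinement monoids have graded interpolation: take $w=0$ in (I), and any decomposition in (II). At the other extreme, the axioms impose no cancellation law at all. A submonoid $M\subseteq L$ is \textbf{unitary} if $a+z=b$ with $a,b\in M$ implies $z\in M$. The following proof uses free adjunction, as in Wehrung's embedding theorem for refinement monoids \cite{W1}.

\begin{proposition}\label{P:hull}
Every countable conical monoid $M$ with order-unit $u$ is a unitary submonoid of a countable conical monoid that has graded interpolation and order-unit $u$.
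\end{proposition}

\begin{proof}
Consider one instance of an axiom in $M$, and adjoin a solution by generators and relations.
\begin{itemize}
\item For $x_1+x_2=y_1+y_2$ with all four terms nonzero, adjoin a matrix $(z_{ij})$ with these row and column sums. Give $z_{11},z_{22}$ degree $1$ and $z_{12},z_{21}$ degree $-1$.
\item For (I) with $c,d\ne0$, adjoin $w$ of degree $1$ and $c',d'$ of degree $-1$, subject to $w+c'=c$, $w+d'=d$ and $x+w=y+w$.
\item For (II) with $c\ne0$, adjoin $c_1,c_2$ of degrees $1,-1$, subject to $c_1+c_2=c$ and $x_i+n_ic_j=y_i+n_ic_j$.
\end{itemize}
The instances omitted already have solutions.

In each case, a generator of degree $1$ plus one of degree $-1$ is a specified nonzero element of $M$. So a word of degree zero can be evaluated in $M$ by pairing off its new generators. The hypothesis of the axiom makes the value independent of the pairing, and invariant under applying a defining relation within the word. Hence $M$ is exactly the degree zero part of the new monoid, and so is a unitary submonoid. A word representing $0$ contains no new generator, so the new monoid is conical. Each new generator lies below an element of $M$, so $u$ remains an order-unit.

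Repeat countably often, treating every instance that arises, and take the union.
\end{proof}

\begin{corollary}
Every monoid produced by Proposition \ref{P:hull} is isomorphic to $V(R)$ for an exchange algebra $R$ over any given finite field. In particular, there is an exchange algebra $R$ with $R^2\cong R^3$ but $R\not\cong R^2$ as right modules, and this algebra is not separative.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T:main}. For the last statement, start from $M=\langle u\mid2u=3u\rangle$.
\end{proof}

Allowing units in Theorem \ref{T:main} widens its scope further. A monoid is \textbf{weakly divisible} if each element has the form $2y+3z$.

\begin{proposition}
Every countable, conical, separative, weakly divisible refinement monoid $M$ is $\bar L$ for some countable monoid $L$ with graded interpolation.
\end{proposition}

\begin{proof}
By Wehrung \cite[Theorem 4.8.9]{W2}, there is an action of a countable group $\Gamma$ on a second countable, locally compact, zero-dimensional Hausdorff space $X$ such that $M$ is $C_c(X,\mathbb N)$ modulo equidecomposability. Let $C=\bigoplus_\Gamma C_c(X,\mathbb Z)$, and put $\partial\psi=\sum_\gamma(\gamma\psi_\gamma-\psi_\gamma)$ for $\psi\in C$. Let $O(f)$ be the union of the translates of the support of $f$.

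Define $L$ to be $C_c(X,\mathbb N)\times C$, with $(f,\psi)$ and $(f',\psi')$ identified when
\[
O(f)=O(f'),\qquad\operatorname{supp}(\psi-\psi')\subseteq O(f),\qquad f-f'=\partial(\psi-\psi').
\]
These conditions make $f+h$ and $f'+h$ equidecomposable for some $h$ supported in $O(f)$, so $f=f'$ in $M$ by separativity. Conversely, equidecomposable functions $f,f'$ differ by $\partial\eta$ with $\eta$ supported in $O(f)=O(f')$. Therefore $\bar L=M$. By definition, $c$ cancels from $x+c=y+c$ in $L$ whenever $O(c)\subseteq O(x)\cap O(y)$.

Weak divisibility gives $c=c_1+c_2$ with $O(c_1)=O(c_2)=O(c)$, and (II) follows.

In (I), the sets $O(x)$ and $O(y)$ agree outside $O(c)\cap O(d)$, and the $C$-components of $x$ and $y$ agree outside $O(x)\cup(O(c)\cap O(d))$. By compactness, it suffices to find $w\le c,d$ with $O(w)$ containing a given compact subset of $O(c)\cap O(d)$. The sets $O(w)$ with $w\le c,d$ cover this intersection. They are also directed. Indeed, let $c=w+c'$, $d=w+d'$ and $w'\le c,d$. Refining twice in $M$ gives $w'=v+v'$ with $v\le c',d'$ and $O(v')\subseteq O(w)$. Then $w+v\le c,d$ and $O(w+v)\supseteq O(w)\cup O(w')$. This proves (I).

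Finally, let $x_1+x_2=y_1+y_2$ in $L$, and write $O_i=O(x_i)$. Lift a refinement from $M$ and adjust it by units, to get $(z_{ij})$ with column sums $y_1,y_2$ and row sums $x_1+g$, $x_2$, where $g=(0,\psi)$. Then $\partial\psi=0$, and $\psi=\psi_1+\psi_2$ with $\psi_i$ supported in $O_i$. Write $\partial\psi_1=a-b$ with $a,b\ge0$ supported in $O_1\cap O_2$. Regard $a,b$ as $(a,0),(b,0)$, and put $g_i=(0,\psi_i)$. Then
\begin{equation}\label{E:flow}
x_1+a+g_1=x_1+b,\qquad x_2+b+g_2=x_2+a.
\end{equation}

We may remove equidecomposable summands from $a$ and $b$. This changes $a-b$ by $\partial\eta$ with $\eta$ supported in $O_1\cap O_2$, and $\eta$ can be transferred between $\psi_1$ and $\psi_2$ so as to preserve \eqref{E:flow}. Refining $x_1+a=x_1+b$ in $M$ and removing the common entry, we get $x_1=x'+a=x'+b$. Repeating this with $x'$ gives $2b\le x_1$. Treating $x_2$ in the same way gives $2a\le x_2$ as well.

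We can now write $b=b_1+b_2$ and $a=a_1+a_2$ with
\[
z_{1j}=z_{1j}'+b_j,\qquad z_{2j}=z'_{2j}+a_j,\qquad O(z'_{i1}+z'_{i2})=O_i.
\]
Interchange $a_j$ and $b_j$ in each column. The column sums are unchanged. By \eqref{E:flow} and cancellation, the row sums become $x_1+g_2$ and $x_2-g_2$. Moving the unit $g_2$ from the $(1,1)$ entry to the $(2,1)$ entry gives the required refinement.
\end{proof}

\end{document}
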